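\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ye}{\mathcal{Y}_\varepsilon}
\newcommand{\Yb}{\overline{\mathcal{Y}}_\varepsilon}

\begin{document}

\title[Coexact spectral gaps and torsion growth]{Coexact $1$-form spectral gaps and torsion growth of hyperbolic rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a family of hyperbolic rational homology spheres with a uniform coexact $1$-form spectral gap has exponential torsion growth. This happens exactly when its Benjamini--Schramm limit has non-zero first integral homology with positive probability. As a consequence, a gap forces exponential growth for all arithmetic rational homology spheres whose quaternion algebra ramifies at a finite prime. We also prove that integral homology spheres with a uniform gap are uniformly Gromov hyperbolic, and that their first eigenvalue on functions is $O(1/\vol)$.
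\end{abstract}

\maketitle

\section*{Introduction}

Let $Y$ be a hyperbolic rational homology sphere, and let $\lambda_1^*(Y)$ be the smallest eigenvalue of the Hodge Laplacian on coexact $1$-forms. A main reason to study this eigenvalue is its expected influence on the size of the finite group $H_1(Y)=H_1(Y;\Z)$. For congruence manifolds converging to $\mathbb{H}^3$, the torsion grows exponentially in the volume provided small eigenvalues are scarce \cite{BV,BSV,LS}. Such manifolds never have $\lambda_1^*$ bounded away from zero. Families which do were first constructed by Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ}, and arithmetic ones were found by Lin and Lipnowski \cite{LL26}. For these families the relation with torsion has been unclear. It is shown in \cite{AAGLZ} that a uniform gap gives exponential growth when the rank of $\pi_1$ is bounded, and unbounded growth when there is a tame geometric limit. However, the same paper produces infinitely many \textit{integral} homology spheres with a uniform gap.

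In this paper we decide the question for an arbitrary family with a uniform gap. Fix $\varepsilon>0$, and denote by $\Ye$ the set of hyperbolic rational homology spheres with $\lambda_1^*\geq\varepsilon$. A sequence $\{Y_n\}$ \textit{Benjamini--Schramm converges} to a random pointed manifold $(X,o)$ if $Y_n$, pointed at a uniformly random point, converges to $(X,o)$ in distribution for the geometric topology. Every sequence in $\Ye$ has a convergent subsequence.

\begin{thm}\label{thm1}
Let $\{Y_n\}$ be a sequence in $\Ye$ with $\vol(Y_n)\to\infty$ which Benjamini--Schramm converges to $(X,o)$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\liminf_{n\to\infty} \log|H_1(Y_n)|/\vol(Y_n)=0$;
\item[(b)] $\lim_{n\to\infty} \log|H_1(Y_n)|/\vol(Y_n)=0$;
\item[(c)] for every $\ell>0$, the proportion of points $x\in Y_n$ for which $H_1(B(x,\ell))\to H_1(Y_n)$ is non-zero tends to $0$;
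\item[(d)] $H_1(X;\Z)=0$ almost surely.
\end{enumerate}
If these conditions hold, then $X$ is almost surely Gromov hyperbolic and recurrent for Brownian motion.
\end{thm}

So, in the presence of a gap, the homology is exponentially large as soon as a definite proportion of short loops are not null-homologous. Both cases occur. The families of \cite{LL26} converge to the product of a surface and a line, while the integral homology spheres of \cite{AAGLZ} satisfy (b).

The proof uses linking numbers in place of analytic torsion. The gap makes the Gauss linking integral decay exponentially with distance, so linking numbers make sense in $X$. If one of them is not an integer, we find exponentially many homology classes in $Y_n$. If they are all integers, every loop gives a circle-valued function which varies very slowly far from the loop. An index theorem shows that these functions separate distant points, and this severely constrains the shape of $X$.

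\subsubsection*{Arithmeticity} Condition (d) says that $\pi_1(X)$ is perfect, and this can often be excluded algebraically.

\begin{thm}\label{thm2}
For every $\varepsilon>0$ there is $c>0$ such that
\begin{equation*}
\log|H_1(Y)|\geq c\cdot\vol(Y)
\end{equation*}
for every \textbf{arithmetic} $Y\in\Ye$ whose invariant quaternion algebra ramifies at some finite prime. If $\Gamma$ is any residually solvable cocompact lattice in $\mathrm{Isom}(\mathbb{H}^3)$, the same inequality holds for all $Y\in\Ye$ covering $\mathbb{H}^3/\Gamma$, with $c$ depending also on $\Gamma$.
\end{thm}

The ramification hypothesis is automatic when the invariant trace field is quadratic or has odd degree. In particular it holds throughout the commensurability class of the arithmetic family of \cite{LL26}. The hypothesis on $\Gamma$ cannot be dropped, as \cite{AAGLZ} contains a tower of covers with uniform gap and bounded homology.

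\subsubsection*{Integral homology spheres} For integral homology spheres the same ideas apply to each individual manifold. We write $\lambda_1$ for the first positive eigenvalue on functions.

\begin{thm}\label{thm3}
For every $\varepsilon>0$ there are $\delta$ and $C$ with the following property. If $Y\in\Ye$ is an integral homology sphere, then the metric space $Y$ is $\delta$-hyperbolic, and
\begin{equation*}
\lambda_1(Y)\cdot\vol(Y)\leq C.
\end{equation*}
\end{thm}

The first assertion is about triangles of minimizing geodesics in $Y$ itself, not in its universal cover. The second has the form of Hersch's inequality for the two-sphere \cite{Her}. Similarly, the recurrence in Theorem \ref{thm1} parallels the theorem of Benjamini and Schramm on limits of planar graphs \cite{BeS}.

\subsubsection*{Relation to other work} Besides \cite{AAGLZ}, the closest earlier result is due to Zung \cite{Zun}. He showed that three-manifolds which are expanders in all dimensions, in the sense of filling inequalities, have large torsion; see \cite{Rud} for a version for $2$-complexes. Theorem \ref{thm1} assumes no expansion for functions. A link between integral filling inequalities in towers and hyperbolicity of the fundamental group appears in \cite{KN}. Our index argument adapts that of Vafa and Witten \cite{VW} for Dirac operators; compare \cite{Bar,Lot}.

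Our constants come from compactness and are not explicit. The uniform gap is essential, since the integral homology spheres of \cite{BD} converge to $\mathbb{H}^3$, which is transient. In particular, we prove nothing about the congruence towers of \cite{BV}. We also do not decide whether Theorem \ref{thm2} holds for algebras unramified at all finite primes.

\section{Linking numbers and geometric limits}

From now on, $C$ and $c$ denote positive constants depending only on $\varepsilon$, which may change from line to line. Paths and loops are piecewise smooth, and a geodesic is \textit{minimizing} if it is an isometric embedding of an interval. We orient all manifolds; the choice only affects signs. We begin with a known fact \cite{LL22,AAGLZ}.

\begin{lemma}\label{inj}
There is $\iota\in(0,1]$ such that every $Y\in\Ye$ has injectivity radius at least $\iota$.
\end{lemma}
\begin{proof}
Consider an embedded tube of radius $R>1$ around a closed geodesic, with metric $d\rho^2+\sinh^2\rho\, d\phi^2+\cosh^2\rho\, dt^2$. If $f$ is supported in $(1,R)$, the form $f(\rho)dt$ is coclosed, hence coexact. Its Rayleigh quotient is $\int (f')^2\tanh\rho\,d\rho\big/\int f^2\tanh\rho\,d\rho$. The gap therefore bounds $R$. Since very short geodesics have very large tubes \cite{Mey}, the result follows.
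\end{proof}

Elliptic regularity and the Sobolev embedding then give, for every $1$-form $\alpha$ on $Y\in\Ye$,
\begin{equation}\label{sobolev}
|\alpha(x)|^2\leq C\int_{B(x,1)}\left(|\alpha|^2+|\Delta\alpha|^2\right)\leq C\|(1+\Delta)\alpha\|^2,
\end{equation}
and similarly for derivatives of $\alpha$, using higher powers of $\Delta$. Here and below $\|\cdot\|$ is the $L^2$ norm or the associated operator norm.

The \textit{Biot--Savart operator} on $1$-forms is the self-adjoint operator
\begin{equation}\label{BS}
F=\ast d\,\Delta^{-1}=\int_0^\infty \ast d\,e^{-t\Delta}\,dt.
\end{equation}
Its kernel $F(x,y)$ is smooth off the diagonal. For disjoint paths $\gamma$ and $\gamma'$, \textit{not necessarily closed}, we set
\begin{equation*}
a_\gamma(x)=\int_\gamma F(x,\cdot),\qquad \lk(\gamma,\gamma')=\int_{\gamma'}a_\gamma=\int_\gamma a_{\gamma'},
\end{equation*}
so that $a_\gamma$ is a $1$-form on the complement of $\gamma$. An integral $1$-cycle $z$ defines a coclosed distributional $1$-form, and hence $\ast da_z=d^*d\Delta^{-1}z=z$. By Stokes' theorem, $\lk$ restricts on disjoint cycles to the usual rational linking number, up to a sign convention. In particular:
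\begin{enumerate}
\item[(L1)] if $z$ is an embedded loop, then $a_z$ has integral $\pm1$ on its small meridians;
\item[(L2)] if $z$ and $w$ are disjoint integral cycles and $z$ is null-homologous, then $\lk(z,w)\in\Z$.
\end{enumerate}

The Laplacian on $1$-forms may have very small eigenvalues coming from exact forms, but $\ast d$ annihilates these. Therefore, for every $k$,
\begin{equation}\label{tail}
\|(1+\Delta)^k\ast d\,e^{-t\Delta}\|\leq\sup_{\lambda\geq\varepsilon}\,(1+\lambda)^k\sqrt{\lambda}\,e^{-t\lambda}\leq C_k\,e^{-\varepsilon t/2}\qquad\text{for }t\geq1.
\end{equation}
We combine this with finite propagation speed, in the manner of \cite{CGT}.

\begin{lemma}\label{decay}
For $Y\in\Ye$ and $R\geq1$, there is a smoothing operator $F^R$ whose kernel equals $F(x,y)$ when $d(x,y)>R$, and which satisfies $\|(1+\Delta)F^R(1+\Delta)\|\leq Ce^{-cR}$.
\end{lemma}
\begin{proof}
We have
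\begin{equation*}
\int_0^Re^{-t\Delta}dt=\int_\R g_R(s)\cos(s\sqrt\Delta)\,ds,\qquad g_R(s)=\int_0^R\frac{e^{-s^2/4t}}{\sqrt{4\pi t}}\,dt.
\end{equation*}
Fix a smooth even function $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Put $k_R(s)=(1-\chi(s/R))g_R(s)$ and
\begin{equation*}
F^R=\int_R^\infty\ast d\,e^{-t\Delta}dt+\ast d\int_\R k_R(s)\cos(s\sqrt\Delta)\,ds.
\end{equation*}
The difference $F-F^R$ only involves wave operators with $|s|\leq R$, so its kernel vanishes when $d(x,y)>R$. The first summand of $F^R$ satisfies the required bound by (\ref{tail}).

For the second, note that $s^2/8t\geq |s|/32+1/(64t)$ when $|s|\geq R/2$ and $t\leq R$. The $j$th derivative in $s$ of the integrand of $g_R$ is at most $C_jt^{-(j+1)/2}e^{-s^2/8t}$, so $|k_R^{(j)}(s)|\leq C_jRe^{-|s|/32}$. As $k_R$ vanishes for $|s|\leq R/2$, its Fourier transform is a Schwartz function with $(1+\xi^2)^3|\widehat{k}_R(\xi)|\leq Ce^{-cR}$. The spectral theorem concludes the proof.
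\end{proof}

By (\ref{sobolev}), the lemma implies
\begin{equation}\label{kernel}
|F(x,y)|\leq Ce^{-c\,d(x,y)}\ \text{ if }d(x,y)\geq2,\qquad \int_{d(x,y)>R}|F(x,y)|^2dy\leq Ce^{-cR}\ \text{ if }R\geq 1.
\end{equation}
If $\sigma$ is a minimizing geodesic and $\sigma(t_0)$ is its closest point to $x$, then $d(x,\sigma(t))\geq|t-t_0|/2$. It follows that, whatever the length of $\sigma$,
\begin{equation}\label{geod}
\int_\sigma|F(x,\cdot)|\leq Ce^{-c\,d(x,\sigma)}\qquad\text{if }d(x,\sigma)\geq2.
\end{equation}

Let $\Yb$ be the closure, in the geometric topology, of the set of pointed manifolds $(Y,x)$ with $Y\in\Ye$. It is compact by Lemma \ref{inj}, and membership does not depend on the base point. Recall that if $(X_n,x_n)\to(X,x)$, then each compact subset of $X$ embeds almost isometrically in $X_n$ for large $n$. We use these embeddings to transfer loops, surfaces and functions.

The heat kernel of $X\in\Yb$ is the sum of the heat kernel of $\mathbb{H}^3$ over the deck group. By the injectivity radius bound and Gaussian decay, it depends continuously on $X$, together with its derivatives. This holds locally uniformly for $t>0$, and up to $t=0$ off the diagonal. For $t\geq 1$, the kernel of $\ast d\,e^{-t\Delta}$ and its derivatives are $O(e^{-\varepsilon t/2})$ uniformly on $\Ye$ by (\ref{tail}), hence uniformly on $\Yb$. So the integral in (\ref{BS}) defines a kernel $F(x,y)$ on every $X\in\Yb$ which, off the diagonal, is smooth and continuous under geometric convergence.

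We define $a_\gamma$ and $\lk$ on $X$ as before; linking numbers of loops are now real numbers. The properties (L1), (L2), (\ref{kernel}) and (\ref{geod}) pass to the limit. For (L2) one transfers a chain bounding $z$, and for the integral in (\ref{kernel}) one uses Fatou's lemma. By (\ref{geod}), $a_\gamma$ is also defined when $\gamma$ is a bi-infinite minimizing geodesic.

\begin{defn}
We say that $X\in\Yb$ has \textit{integral linking} if $\lk(z,w)\in\Z$ for all disjoint loops $z$ and $w$ in $X$.
\end{defn}

By (L2), this holds whenever $H_1(X)=0$.

\section{Fractional linking of geodesics}

The key step is to show that a long minimizing geodesic always links some nearby loop a non-integral number of times.

\begin{prop}\label{key}
There is $L\geq1$, depending only on $\varepsilon$, with the following property. Let $\gamma$ be a minimizing geodesic segment in $X\in\Yb$, and let $p\in\gamma$ be at distance at least $L$ from both endpoints. Then there is a loop $w$ in $B(p,L)\setminus\gamma$, of length at most $L$, such that
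\begin{equation*}
\dist(\lk(\gamma,w),\Z)\geq 1/L.
\end{equation*}
\end{prop}

The proof relies on a version of the Vafa--Witten inequality \cite{VW}. Since we have no gap on exact forms, we first create one with a mass term.

\begin{lemma}\label{VW}
Let $X\in\Yb$, and let $u$ be a Lipschitz map from $X$ to the unit sphere $S^3$ which is constant outside a compact set and has non-zero degree. Then $\mathrm{Lip}(u)\geq\sqrt\varepsilon/6$.
\end{lemma}
\begin{proof}
By transferring $u$ and smoothing it, we can assume that $X=Y\in\Ye$ and that $u$ is smooth. Set $m=\sqrt\varepsilon/2$, and consider the self-adjoint operator
\begin{equation*}
D(a,f)=(\ast da+df+ma,\ d^*a-mf)\qquad\text{on }\Omega^1\oplus\Omega^0.
\end{equation*}
On coexact forms it is $\ast d+m$, whose eigenvalues have absolute value at least $\sqrt\varepsilon-m=m$. On the orthogonal complement $d\Omega^0\oplus\Omega^0$ we have $D^2=\Delta+m^2$. So $D$ has no spectrum in $(-m,m)$.

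If we identify $\Lambda^0\oplus\Lambda^1$ with the quaternions, the symbol of $D$ is left multiplication. It is thus the symbol of the spin Dirac operator twisted by a bundle of rank two. Let $D$ act on $\mathbb{C}^2$-valued forms, and view $u$ as a map to $SU(2)$. The operator $A=u^{-1}Du-D$ is Clifford multiplication by $u^{-1}du$, so $\|A\|\leq3\,\mathrm{Lip}(u)$. The spectral flow of $D+tA$, for $t\in[0,1]$, is the index of the corresponding operator on $S^1\times Y$ twisted by the bundle with clutching function $u$ \cite[Section 7]{APS}. By the index theorem this is $\pm2\deg(u)\neq0$. Hence some $D+tA$ has a kernel, which forces $\|A\|\geq m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose that $(X_n,\gamma_n,p_n)$ is a counterexample for $L=n$. Along a subsequence these converge to $(X,\gamma,p)$, where $\gamma:\R\to X$ is minimizing and $\gamma(0)=p$. By (\ref{geod}) and the continuity of $F$, the forms $a_{\gamma_n}$ converge to $a_\gamma$ locally uniformly off $\gamma$. Hence $a_\gamma$ has integer integral on every loop in $X\setminus\gamma$, and
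\begin{equation*}
\theta=\exp\left(2\pi i\int a_\gamma\right):X\setminus\gamma\to S^1
\end{equation*}
is a well-defined $C^1$ map. If $z$ is an embedded loop which agrees with $\gamma$ near $p$, then $a_\gamma-a_z$ is bounded near $p$. By (L1), $\theta$ has degree $\pm1$ on small meridians of $\gamma$.

Let $\rho$ be the distance to $\gamma$, and let $s(x)=\lim_{t\to\infty}(t-d(x,\gamma(t)))$ be the Busemann function. Both are $1$-Lipschitz, and $s(\gamma(t))=t$, so $d(x,p)\leq|s(x)|+2\rho(x)$. For $r\geq 0$, the maps
\begin{equation*}
\Phi_r=\big(s,\ \max(\rho-r,0)\cdot\theta\big):X\to\R\times\mathbb{C}
\end{equation*}
are therefore continuous, proper, and properly homotopic to each other.

The only zero of $\Phi_0$ is $p$. In Fermi coordinates $(t,\rho,\phi)$ near $p$ we have $|s-t|\leq\rho$. So on the boundary of a small cylinder $\{|t|\leq2\rho_0,\ \rho\leq \rho_0\}$, the linear homotopy from $\Phi_0$ to $(t,\rho\theta)$ avoids the origin. This shows that $\Phi_0$, and hence every $\Phi_r$, has degree $\pm1$.

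For large $r$, (\ref{geod}) gives $|d\theta|\leq1/r$ wherever $\rho\geq r$. Then $|d\Phi_r|\leq3$ almost everywhere on $\{\rho\leq2r\}$, while $|\Phi_r|>r$ outside this set. Compose $\Phi_r$ with the $(\pi/r)$-Lipschitz map $\R^3\to S^3$ which collapses the complement of the ball of radius $r$. The result has degree $\pm1$ and Lipschitz constant at most $3\pi/r$. For large $r$ this contradicts Lemma \ref{VW}.
\end{proof}

We fix $L$ as in the proposition, and draw two consequences for manifolds with integral linking.

\begin{prop}\label{hyp}
There is $\delta$, depending only on $\varepsilon$, such that every $X\in\Yb$ with integral linking is $\delta$-hyperbolic.
\end{prop}
\begin{proof}
Let $z$ be a triangle of minimizing geodesics. Suppose that a point $p$ on the side $\gamma$ is at distance $T\geq L+2$ from the union of the other two sides, and let $w$ be given by Proposition \ref{key}. Since $\lk(z,w)\in\Z$, applying (\ref{geod}) to the other two sides yields
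\begin{equation*}
1/L\leq|\lk(z,w)-\lk(\gamma,w)|\leq CLe^{-c(T-L)}.
\end{equation*}
This bounds $T$, so triangles are uniformly slim.
\end{proof}

\begin{lemma}\label{separate}
Suppose that $X\in\Yb$ has integral linking. Let $p$ lie on a minimizing geodesic from $x$ to $y$, at distance at least $L+3$ from both. Then there is a Lipschitz function $h:X\to\mathbb{C}$ with $|h(x)-h(y)|\geq4/L$ such that
\begin{equation*}
|dh|\leq Ce^{-c\,d(p,\cdot)}\qquad\text{and}\qquad\|dh\|_{L^2(X\setminus B(p,R))}\leq Ce^{-cR}\ \text{ for all }R\geq0.
\end{equation*}
\end{lemma}
\begin{proof}
Call the geodesic $\gamma$, and take $w$ from Proposition \ref{key}. By integral linking, the function $\theta_w=\exp(2\pi i\int a_w)$ is well defined on $X\setminus w$. We have $\theta_w(y)/\theta_w(x)=e^{2\pi i\,\lk(\gamma,w)}$, so $|\theta_w(x)-\theta_w(y)|\geq4/L$. Let $h$ be the product of $\theta_w$ with a $1$-Lipschitz cutoff which is $0$ on $B(p,L+2)$ and $1$ outside $B(p,L+3)$. Both estimates follow by integrating (\ref{kernel}) along $w$.
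\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
An integral homology sphere has integral linking, so the first assertion is Proposition \ref{hyp}. After enlarging $\delta$, we can assume that $\delta>0$ and that triangles are $\delta$-thin in the sense of \cite[III.H.1]{BH}. Since $\lambda_1\leq C$ by Lemma \ref{inj}, we can also assume that $V=\vol(Y)$ is large.

We first find a ball met by many geodesics, as is done for graphs in \cite{CDV}. Let $o$ minimize the average distance to the points of $Y$. Suppose that the Gromov product $(x|y)_o$ is at least $2\delta$ for three quarters of the pairs $(x,y)$. Then for some $x$ this holds for at least three quarters of the points $y$. Move $o$ a distance $2\delta$ towards $x$. Its distance to those $y$ drops by at least $\delta$, and its distance to the others grows by at most $2\delta$. This contradicts minimality. So at least a quarter of the pairs have $(x|y)_o<2\delta$, and these are joined by a minimizing geodesic passing within $3\delta$ of $o$.

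Fix $R\geq L+3+3\delta$, to be chosen in terms of $\varepsilon$. Let $P$ be the set of such pairs with $x,y\notin B(o,R)$. For large $V$ it has measure at least $V^2/8$. For each pair in $P$, Lemma \ref{separate} gives a function $h$ with $|h(x)-h(y)|\geq4/L$ and
\begin{equation}\label{adm}
|dh|\leq Ce^{-c\,d(o,\cdot)},\qquad\|dh\|\leq C,
\end{equation}
where the constants do not depend on $R$.

Cover the closure of $B(o,R)$ by $N$ closed balls $B_i$ of radius $1/R$, with $N$ bounded in terms of $R$ and $\iota$. Let $U_i$ be the set of $x\notin B(o,R)$ such that some minimizing geodesic from $o$ to $x$ lies in $B_i$ at time $R$. Integrating along these geodesics, we see that any function satisfying (\ref{adm}) oscillates by at most $C(e^{-cR}+1/R)$ on $U_i$. Choose $R$ so that this is at most $1/L$.

Some product $U_i\times U_j$ meets $P$ and has measure at least $V^2/8N^2$. The function $h$ attached to a pair in this intersection satisfies $|h(x')-h(y')|\geq2/L$ for all $(x',y')\in U_i\times U_j$. Therefore
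\begin{equation*}
\lambda_1(Y)\leq\frac{2V\|dh\|^2}{\iint|h(x')-h(y')|^2\,dx'dy'}\leq\frac{C}{V}.\qedhere
\end{equation*}
\end{proof}

\section{Torsion growth}

Let $Y_n$ and $(X,o)$ be as in Theorem \ref{thm1}, and write $V_n=\vol(Y_n)$. The limit lies in $\Yb$. It is almost surely non-compact, hence of infinite volume. We first treat the case of non-integral linking.

\begin{prop}\label{lower}
Suppose that, with positive probability, $X$ does not have integral linking. Then conditions (a) and (c) of Theorem \ref{thm1} both fail.
\end{prop}
\begin{proof}
Say that a point $x$ is \textit{$\ell$-fractional} if $B(x,\ell)$ contains disjoint loops $z,w$ of length less than $\ell$ with $\dist(\lk(z,w),\Z)>1/\ell$. This is an open condition on $\Yb$, and for some $\ell$ the point $o$ satisfies it with positive probability. So there is $\kappa>0$ such that, for large $n$, the $\ell$-fractional points of $Y_n$ have volume at least $\kappa V_n$. By (L2), condition (c) fails.

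Let $R\geq1$, and choose a maximal $(R+2\ell+2)$-separated set $x_1,\dots,x_k$ of such points, with loops $z_i,w_i$. Then $k\geq\kappa'V_n$, where $\kappa'>0$ depends on $R$ but not on $n$. The balls $B(x_i,\ell+1)$ are disjoint. By the first inequality in (\ref{sobolev}), the operator
\begin{equation*}
Z:L^2\Omega^1(Y_n)\to\R^k,\qquad Z\alpha=\left(\int_{z_i}(1+\Delta)^{-1}\alpha\right)_{i}
\end{equation*}
has norm at most $C\ell$. So does the operator $W$ defined in the same way from the $w_i$. By Lemma \ref{decay}, the matrix $Z(1+\Delta)F^R(1+\Delta)W^*$ has norm at most $C\ell^2e^{-cR}$, and its off-diagonal entries are $\lk(z_i,w_j)$. Let $E$ be obtained from it by setting the diagonal to zero; this at most doubles the norm. Fix $R$, independently of $n$, so that $\|E\|<1/\ell$.

Suppose that $\sum v_iz_i$ is null-homologous for some $v\in\{0,\pm1\}^k$. By (L2),
\begin{equation*}
v_j\,\lk(z_j,w_j)+(E^Tv)_j\in\Z\qquad\text{for all }j.
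\end{equation*}
Thus $|(E^Tv)_j|\geq|v_j|/\ell$ for all $j$, which forces $v=0$. The $2^k$ subset sums of the $z_i$ are therefore distinct in $H_1(Y_n)$, and (a) fails.
\end{proof}

For the integral case we use the mass transport principle, which holds for every Benjamini--Schramm limit \cite{AB}. It states that
\begin{equation*}
\mathbb{E}\int_Xf(X,o,x)\,dx=\mathbb{E}\int_Xf(X,x,o)\,dx
\end{equation*}
for every non-negative Borel function $f$ of doubly pointed manifolds. Given a Borel property of pointed manifolds, let $A\subset X$ be the set of points having it. Take $f(X,x,y)=1_A(y)$, and then $f(X,x,y)=1_A(y)1_{\{\vol(A)\leq T\}}$ for finite $T$. Since $\vol(X)=\infty$, we obtain:
\begin{enumerate}
\item[(M1)] if $o\notin A$ almost surely, then $\vol(A)=0$ almost surely;
\item[(M2)] almost surely, if $o\in A$ then $\vol(A)=\infty$.
\end{enumerate}

\begin{lemma}\label{harmonic}
Almost surely, $X$ has no non-zero $L^2$ harmonic $1$-forms.
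\end{lemma}
\begin{proof}
Write $\Delta_j$ for the Laplacian on $j$-forms. The Hodge decomposition of $Y_n$ gives, for $t\geq1$,
\begin{equation*}
\tr\, e^{-t\Delta_1}\leq e^{-\varepsilon(t-1)}\,\tr\, e^{-\Delta_1}+\tr\, e^{-t\Delta_0}.
\end{equation*}
Dividing by $V_n$ and using the continuity of heat kernels on $\Yb$, we find
\begin{equation*}
\mathbb{E}\,\tr\, e^{-t\Delta_1}(o,o)\leq Ce^{-\varepsilon t}+\mathbb{E}\,e^{-t\Delta_0}(o,o).
\end{equation*}
As $t\to\infty$, the diagonal of each heat kernel decreases to that of the projection onto $L^2$ harmonic forms. For functions this projection is zero, because the volume is infinite. Hence, almost surely, all $L^2$ harmonic $1$-forms vanish at $o$. By (M1) they vanish identically.
\end{proof}

We recall two standard facts \cite{Gri}. A complete manifold is recurrent if and only if each compact set admits smooth compactly supported functions, equal to $1$ near it, with arbitrarily small Dirichlet energy. Otherwise it is transient, and has a positive Green's function.

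\begin{prop}\label{recurrent}
If $X$ almost surely has integral linking, then it is almost surely recurrent.
\end{prop}
\begin{proof}
Denote by $\bar h(x)$ the average of a function $h$ over $B(x,1)$. When $X$ is transient, let $\xi_x\in L^2\Omega^1$ be the differential of the Green potential of the uniform probability measure on $B(x,1)$. It depends measurably on $(X,x)$, since the Green's function is the time integral of the heat kernel. It satisfies $\bar h(x)=\langle dh,\xi_x\rangle$ for all $h\in C_c^\infty(X)$.

Now let $h$ be any Lipschitz function with $dh\in L^2$. By Lemma \ref{harmonic} and the $L^2$ Hodge decomposition, $dh$ is a limit of forms $dh_k$ with $h_k\in C_c^\infty(X)$. The Poincar\'e inequality on a compact connected domain containing $B(x,1)\cup B(y,1)$ then shows that
\begin{equation}\label{green}
\bar h(x)-\bar h(y)=\langle dh,\xi_x-\xi_y\rangle.
\end{equation}

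Suppose that $X$ is transient with positive probability, and let $\beta>0$. For some $T$, with positive probability, $o$ belongs to the set
\begin{equation*}
A=\left\{x:\ \|\xi_x\|\leq T,\ \ \|\xi_x\|_{L^2(X\setminus B(x,T))}\leq\beta\right\}.
\end{equation*}
By (M2), there is a transient $X$ with integral linking for which (\ref{green}) holds and $A$ is unbounded. Take $x,y\in A$ at a large distance $2r$, and apply Lemma \ref{separate} at the midpoint of a minimizing geodesic between them. The pointwise bound on $dh$ gives
\begin{equation*}
|\bar h(x)-\bar h(y)|\geq4/L-Ce^{-cr}.
\end{equation*}
On the other hand, splitting $X$ into $B(x,T)$ and its complement, the $L^2$ bound gives
\begin{equation*}
|\langle dh,\xi_x\rangle|\leq CTe^{-c(r-T)}+C\beta,
\end{equation*}
and likewise for $y$. Letting $r\to\infty$ in (\ref{green}), we obtain $4/L\leq C\beta$. As $\beta$ was arbitrary, this is a contradiction.
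\end{proof}

\begin{prop}\label{acyclic}
If $X\in\Yb$ is recurrent and has integral linking, then $H_1(X)=0$.
\end{prop}
\begin{proof}
Let $z$ be a smoothly embedded loop, $\nu$ a thin tubular neighborhood of it, and $K$ its closed $2$-neighborhood. The map $\theta=\exp(2\pi i\int a_z):X\setminus z\to S^1$ is smooth, and $d\theta\in L^2(X\setminus K)$ by (\ref{kernel}). Let $\psi\in C_c^\infty(X)$ be equal to $1$ near $K$. By the coarea formula,
\begin{equation*}
\int_{S^1}\int_0^1\mathrm{length}\left(\theta^{-1}(\tau)\cap\psi^{-1}(t)\right)dt\,d\tau\leq\|d\theta\|_{L^2(X\setminus K)}\,\|d\psi\|.
\end{equation*}
By recurrence, we can make the right hand side as small as we like. So there is a regular value $(\tau,t)$ of $(\theta,\psi)$, with $0<t<1$, whose preimage has length less than $\iota$. By Sard's theorem we can also assume that $\tau$ is a regular value of $\theta$ and of $\theta|_{\partial\nu}$.

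Then $\theta^{-1}(\tau)\cap\{\psi\geq t\}\setminus\mathrm{int}(\nu)$ is a compact oriented surface. The part of its boundary on $\partial\nu$ meets the meridian algebraically once by (L1), so it is homologous to $\pm z$. The other boundary curves are shorter than $\iota$, hence contractible. Thus $z$ is null-homologous.
\end{proof}

It remains to bound the torsion from above.

\begin{prop}\label{upper}
If $X$ is almost surely recurrent and condition (c) holds, then condition (b) holds.
\end{prop}
\begin{proof}
Set $r=\iota/10$, and choose a maximal $r$-separated set in $Y_n$. The nerve of the corresponding cover by $r$-balls is homotopy equivalent to $Y_n$. Its $1$-skeleton $G_n$, which we map to $Y_n$ with geodesic edges, has at most $CV_n$ vertices, each of degree at most $C$. Fix $\kappa>0$. We first cut $G_n$ into pieces of bounded size, by the greedy procedure usual in proofs of hyperfiniteness.

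Call a point $x$ \textit{good} if there is $\psi\in C_c^\infty(B(x,R))$, equal to $1$ near the closure of $B(x,1)$, with $\|d\psi\|<\kappa$. This is an open condition. By recurrence we can fix $R$ so that, for large $n$, the good points of $Y_n$ have volume at least $(1-\kappa)V_n$. Call a vertex good if it lies within $r/2$ of a good point. All but $C\kappa V_n$ vertices are good.

Let $v$ be a good vertex. Averaging the corresponding $\psi$ over $r$-balls, we obtain a function $u$ on the vertices with $u(v)=1$, supported on at most $K=K(R)$ vertices. By the Poincar\'e inequality, the sum of $|u(v')-u(v'')|^2$ over all edges $v'v''$ is at most $C\kappa^2$. Let $U$ be any set of vertices containing $v$. Since $\sum_Uu^2\geq1$, the Cauchy--Schwarz inequality gives
\begin{equation*}
\sum_{\text{edges }v'v''\text{ in }U}\left|u(v')^2-u(v'')^2\right|\leq C\kappa\sum_Uu^2.
\end{equation*}
Hence some superlevel set $S\subset U$ of $u^2$ has $1\leq|S|\leq K$ and is joined to $U\setminus S$ by at most $C\kappa|S|$ edges. Starting from the set of all vertices, remove such sets $S$ one at a time until no good vertex is left, and then isolate the remaining vertices. We have deleted at most $C\kappa V_n$ edges, and every component now has at most $K$ vertices.

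Apply (c) with $\ell=(2K+1)r$. It shows that the components containing a loop which is non-zero in $H_1(Y_n)$ have $o(V_n)$ vertices in total. Delete their edges as well. For large $n$, the set $\mathcal{D}$ of deleted edges still has at most $C\kappa V_n$ elements.

Every character $H_1(Y_n)\to\R/\Z$ is now represented by a simplicial cocycle on the nerve which vanishes outside $\mathcal{D}$. Divide $\R/\Z$ into three half-open arcs of equal length. Suppose that, on each edge of $\mathcal{D}$, two such cocycles take values in the same arc. Their difference then lifts to a real cochain with values in $(-1/3,1/3)$. Its coboundary is integral and less than $1$ in absolute value, so it vanishes. As $b_1(Y_n)=0$, the lift is exact, and the two characters agree. Therefore
\begin{equation*}
|H_1(Y_n)|\leq3^{|\mathcal{D}|}\leq3^{C\kappa V_n}
\end{equation*}
for large $n$. Since $\kappa$ was arbitrary, (b) follows.
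\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{lower}, each of (a) and (c) implies that $X$ almost surely has integral linking. So does (d), by (L2). Also, (b) implies (a).

Assume then that $X$ almost surely has integral linking. By Propositions \ref{hyp}, \ref{recurrent} and \ref{acyclic}, it is almost surely $\delta$-hyperbolic and recurrent, and (d) holds. When $H_1(X)=0$, the ball $B(o,\ell+1)$ lies in a compact submanifold whose first homology dies in a larger compact submanifold. Transferring the latter, we see that $H_1(B(x',\ell))\to H_1(X')$ vanishes for all $(X',x')$ in a neighborhood of $(X,o)$. This gives (c), and (b) follows from Proposition \ref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We start with the second statement. No non-trivial subgroup of a residually solvable group $\Gamma$ is perfect. Suppose that $Y_n\in\Ye$ cover $\mathbb{H}^3/\Gamma$ and that $\log|H_1(Y_n)|/\vol(Y_n)\to0$. Since $H_1(Y_n)\neq0$, the volumes tend to infinity. Pass to a subsequence converging to $(X,o)$. The pointed manifold covers of a compact orbifold form a closed set in the geometric topology, so $X=\mathbb{H}^3/\Lambda$ for a subgroup $\Lambda$ of $\Gamma$. By Theorem \ref{thm1}, almost surely $\Lambda$ is perfect and $X$ is recurrent. But then $\Lambda$ is trivial and $X=\mathbb{H}^3$, which is transient. This is a contradiction.

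For the first statement we use a theorem of Fr\k{a}czyk and Raimbault \cite{FR}: the quotients of $\mathbb{H}^3$ by any sequence of pairwise non-conjugate congruence lattices, and in particular of maximal arithmetic lattices, Benjamini--Schramm converge to $\mathbb{H}^3$. By Lemma \ref{VW}, a manifold in $\Ye$ contains no embedded hyperbolic ball of radius greater than $6\pi/\sqrt\varepsilon$. Since embedded balls lift to covers, each arithmetic manifold in $\Ye$ covers one of finitely many maximal arithmetic orbifolds $\mathbb{H}^3/\Gamma$.

If $B$ is the invariant quaternion algebra of such a $\Gamma$ and $k$ is its center, then $\Gamma$ embeds in $B^\times/k^\times$ \cite[Ch.~8]{MR}. If $B$ ramifies at a finite prime $\mathfrak{p}$, then $B_\mathfrak{p}$ is a division algebra. Its valuation filtration shows that the profinite group $B_\mathfrak{p}^\times/k_\mathfrak{p}^\times$ is prosolvable. So $\Gamma$ is residually solvable, and the second statement applies to each of these finitely many lattices.
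\end{proof}

\end{document}
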